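# Dirichlet's sign problem for polynomials via Nichols algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a finite field $\mathbf F_q$ of odd characteristic, and let $P\in\mathbf F_q[t]$ be monic and irreducible of odd degree $n$. Modulo $P$, the product of all monic polynomials of smaller degree is a constant, the analogue of the sign of $((p-1)/2)!$ modulo a prime $p\equiv 3 \pmod 4$. Using the characters of the alternating groups and a theorem of Kapranov and Schechtman, we prove that this constant is equidistributed in $\mathbf F_q^\times$ as $n\to\infty$. The result has a power saving, holds in arithmetic progressions to any fixed squarefree modulus, and is valid for every odd $q$, including $q=3$. As a consequence, the class number of $\mathbf F_q(t,\sqrt{-P})$ is equidistributed between the two odd classes modulo $4$.

## §1. Introduction

The results of this note are stated in (1.7)–(1.10), with a supplement in the appendix.

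**(1.1)** Let $p\equiv 3\pmod 4$ be a prime. Wilson's theorem gives $((p-1)/2)!\equiv\pm1\pmod p$, and Dirichlet [Di] asked in 1828 which sign occurs. The following is generally expected.

**Conjecture.** *Each sign occurs for half of the primes $p\equiv 3\pmod 4$.*

As far as we know, this is open. It is a statement about class numbers of prime discriminant, by a formula going back to Jacobi.

**Theorem (1.2)** [Mo]. *If $p>3$ and $p\equiv3\pmod 4$, then $((p-1)/2)!\equiv(-1)^{(h(-p)+1)/2}\pmod p$.* □

We settle the corresponding problem over $\mathbf F_q[t]$. We do not prove the conjecture over $\mathbf Z$.

**(1.3)** Fix an odd prime power $q$. Let $\mathcal P_n$ be the set of monic irreducible polynomials of degree $n$ in $\mathbf F_q[t]$. For odd $n$ and $P\in\mathcal P_n$, there is a constant $M(P)\in\mathbf F_q^\times$ such that
$$\prod_{f\text{ monic},\ \deg f<n} f\equiv M(P)\pmod P .$$
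For $q=3$ the product runs over exactly half of the nonzero residues, and $M(P)=\pm1$. Let $h(-P)$ be the class number of $\mathbf F_q(t,\sqrt{-P})$. It is odd, and the quadratic character of $M(P)$ determines it modulo $4$. We recall the proofs in (2.1). For background on such factorials see [Th, Chapter 4] and [LS].

Our main tool is the following algebra. Let $W=\mathbf Cx\oplus\mathbf Cy$, with $x$ even and $y$ odd. The group $S_n$ acts on $W^{\otimes n}$ by permuting the factors, with a sign whenever two $y$'s are exchanged. For a root of unity $\zeta$, the quantum shuffle product on $\bigoplus_n W^{\otimes n}$ is
$$v*v'=\sum_{w}\zeta^{\operatorname{inv}(w)}\,w(v\otimes v')\qquad(v\in W^{\otimes a},\ v'\in W^{\otimes b}).$$
Here $w$ runs over the $(a,b)$-shuffles and $\operatorname{inv}$ counts inversions. The *Nichols algebra* $B=B(\zeta)$ is the subalgebra generated by $W$. Put
$$H_B(u)=\sum_n\dim B_n\,u^n,\qquad T_B(s,u)=\sum_{i,n}\dim\operatorname{Tor}^B_i(\mathbf C,\mathbf C)_n\,s^iu^n .$$

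**Theorem (1.4)** [KS2, §3.3]. *Let each standard generator of the braid group act on $W^{\otimes n}$ by $-\zeta$ times the corresponding transposition. Let $\mathrm{IC}_n$ be the perverse intermediate extension to $\operatorname{Sym}^n\mathbf C$ of the resulting local system. Then*
$$H^{-i}(\operatorname{Sym}^n\mathbf C,\mathrm{IC}_n)\simeq\mathcal H^{-i}(\mathrm{IC}_n)_0\simeq\operatorname{Tor}^{B(\zeta)}_i(\mathbf C,\mathbf C)_n .\qquad\square$$

Other conventions for signs and orientations replace $\zeta$ by $\pm\zeta^{\pm1}$. This is harmless, since we use only the order of $\zeta^2$.

**(1.5)** The distribution of $M(P)$ is governed by the sums $\sum_{P\in\mathcal P_n}\psi(M(P))$, where $\psi$ is a character of $\mathbf F_q^\times$ of order $d>1$. For fixed $n$ and $q\to\infty$, the Lang–Weil estimates apply. For fixed $q$, two cases are within reach of known arguments.

First, multiplying the roots of $P$ by $c\in\mathbf F_q^\times$ multiplies $M(P)$ by $c^{n(n-1)/2}$. So the sum vanishes when $d\nmid n(n-1)/2$. This says nothing in the other degrees, and the symmetry is in general destroyed by a congruence condition on $P$.

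Second, we have $M(P)^2=\operatorname{disc}P$. If $\psi(-1)=1$, then $\psi(M(P))$ is a character of the discriminant, hence essentially a Gauss sum. Cancellation in Gauss sums at primes goes back to Heath-Brown and Patterson [HP], [Pa], and we do not claim it as new. Related sums over function fields have been estimated for large $q$ by topological methods [ES], [Ho].

If $\psi(-1)=-1$, then $\psi(M(P))$ depends on *which* square root of the discriminant $M(P)$ is. This is the situation of Dirichlet's sign when $q\equiv 3\pmod 4$. Apart from the symmetry above, we know of no earlier result in this case for any fixed $q$.

**Question (1.6).** *Fix $q$, and let $n\to\infty$ through odd integers.*

1. *Is $M(P)$ equidistributed in $\mathbf F_q^\times$?*
2. *Is $h(-P)$ congruent to $1$ and to $3$ modulo $4$ equally often?*

Both answers are affirmative. Fix a monic squarefree $Q\in\mathbf F_q[t]$, possibly $Q=1$, and a polynomial $A$ prime to $Q$. Put $\Phi(Q)=|(\mathbf F_q[t]/Q)^\times|$ and $\varphi=(1+\sqrt5)/2$. Implied constants depend only on $q$, $Q$ and an arbitrary $\varepsilon>0$.

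**Main Theorem (1.7).** *For every odd prime power $q$, every $c\in\mathbf F_q^\times$ and every odd $n$,*
$$\#\{P\in\mathcal P_n : P\equiv A\ (\mathrm{mod}\ Q),\ M(P)=c\}=\frac{q^n}{(q-1)\,\Phi(Q)\,n}+O(q^{0.94n}).$$

For the class number, the proof gives a better error term.

**Corollary (1.8).** *Put $\theta=\max(3/4,\ 1/2+\log_q\varphi)$, so that $\theta<1$ always and $\theta=3/4$ for $q\ge7$. For $b\in\{1,3\}$ and odd $n$,*
$$\#\{P\in\mathcal P_n : P\equiv A\ (\mathrm{mod}\ Q),\ h(-P)\equiv b\ (\mathrm{mod}\ 4)\}=\frac{q^n}{2\,\Phi(Q)\,n}+O(q^{(\theta+\varepsilon)n}).$$

We deduce both statements in §2 from an estimate for character sums. Set
$$(\lambda,\kappa)=(\varphi,4)\ \text{ if } d=2,\qquad(\lambda,\kappa)=(2,3)\ \text{ if } d>2 .$$

**Proposition (1.9).** *Let $\psi$ be a character of $\mathbf F_q^\times$ of order $d>1$, and let $\chi$ be a Dirichlet character modulo $Q$. For odd $n$,*
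$$\sum_{P\in\mathcal P_n}\psi(M(P))\chi(P)\ll q^{n/2}\bigl(\max(\lambda,q^{1/\kappa})+\varepsilon\bigr)^n .$$

The number $M(P)$ is the Vandermonde determinant of the roots of $P$, listed in their Frobenius order. The sum is therefore essentially a trace of Frobenius composed with an $n$-cycle. When $\psi(-1)=-1$, Frobenius does not commute with the relevant action of $S_n$, so the usual detection of primes by hook representations (see [Sa1]) does not apply directly. But Frobenius does commute with $A_n$, and we show that this suffices.

To reach every $q$ we pass to intermediate extensions, as Sawin [Sa2] does for multiple Dirichlet series. Theorem (1.4) then reduces the problem to the next bound. The use of quantum shuffle algebras in arithmetic statistics was introduced by Ellenberg, Tran and Westerland [ETW].

**Proposition (1.10).** *Suppose that $\zeta^2$ has order $d>1$, and let $B=B(\zeta)$. Then:*

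1. *$\dim B_n\ll\lambda^n$;*
2. *$T_B(s,u)$ converges whenever $s>0$, $0<u<1/\lambda$ and $s^2u^\kappa<1$.*

The inequality $\varphi<\sqrt3$ is what allows us to include $q=3$.

## §2. Proof of (1.7) and (1.8)

Write $\Delta_n(x_0,\dots,x_{n-1})=\prod_{i<j}(x_j-x_i)$ and $N=(q^n-1)/(q-1)$.

**Lemma (2.1).** *Let $n$ be odd, and let $\alpha$ be a root of $P\in\mathcal P_n$.*

1. *The constant $M(P)$ exists and equals $\Delta_n(\alpha,\alpha^q,\dots,\alpha^{q^{n-1}})$.*
2. *The number $h(-P)$ is odd. If $\psi_2$ is the quadratic character of $\mathbf F_q^\times$, then $\psi_2(M(P))=(-1)^{(N-h(-P))/2}$.*

*Proof.* By Carlitz [Ca], the product of the monic polynomials of degree $j$ is $\prod_{i<j}(t^{q^j}-t^{q^i})$. Multiplying over $j<n$ and putting $t=\alpha$ gives the stated determinant. It is nonzero. Frobenius permutes its arguments by an $n$-cycle, which is even, so it lies in $\mathbf F_q$. This proves (1).

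Since $n$ is odd, quadratic reciprocity gives $\left(\frac fP\right)=\left(\frac{-P}f\right)$ for monic $f$. The class number formula (see [Ro, Chapter 17]) therefore reads
$$h(-P)=\sum_{f\text{ monic},\ \deg f<n}\left(\frac fP\right).$$
The sum has $N$ terms, and $N$ is odd. Hence $h(-P)$ is odd, and exactly $(N-h(-P))/2$ terms equal $-1$. The product of all the terms is $\left(\frac{M(P)}P\right)=\psi_2(M(P))^n=\psi_2(M(P))$. □

**(2.2)** Assume (1.9). Detect the conditions in (1.7) by summing over the characters $\psi$ and $\chi$. The terms with $\psi=1$ give the main term with error $O(q^{n/2})$, by the prime polynomial theorem in progressions [Ro, Theorem 4.8].

The terms with $d=2$ are $O(q^{(\theta+\varepsilon)n})$, and $\theta\le 1/2+\log_3\varphi<0.939$. Terms with $d>2$ occur only for $q\ge5$. Up to $\varepsilon$, their exponent is at most $\max(5/6,\ 1/2+\log_52)<0.931$. This proves (1.7).

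By (2.1)(2), the count in (1.8) involves only $\psi=1$ and $\psi=\psi_2$. This proves (1.8). □

## §3. Proof of (1.9)

In this section we assume (1.10).

**(3.1)** Let $k=\overline{\mathbf F}_q$. Choose a prime $\ell\nmid q$ and identify $\overline{\mathbf Q}_\ell$ with $\mathbf C$. Let $j:X_n\to\mathbf A^n$ be the inclusion of the locus $\Delta_n\ne0$. With $\mathcal L_\psi$ the Kummer sheaf of $\psi$, put
$$K_n=j_{!*}\bigl(\Delta_n^*\mathcal L_\psi[n]\bigr).$$
This perverse sheaf is pure of weight $n$ [BBD, 5.3.2]. It is $A_n$-equivariant over $\mathbf F_q$, because $\Delta_n$ is $A_n$-invariant.

Since $q$ is odd, over $k$ the sheaf $\mathcal L_\psi$ is the pullback of a Kummer sheaf $\mathcal L'$ under squaring. Then $\Delta_n^*\mathcal L_\psi\simeq(\Delta_n^2)^*\mathcal L'$. So over $k$ the action of $A_n$ on $K_n$ extends to an action of $S_n$.

Let $U\subset\mathbf A^1$ be the complement of the $r=\deg Q$ zeros of $Q$. The character $\chi$ defines a lisse sheaf $\mathcal M$ of rank one and finite order on $U$, with Frobenius trace $\chi(P)$ at the closed point $P$. As $Q$ is squarefree, $\mathcal M$ is geometrically a tensor product of Kummer sheaves centered at the zeros of $Q$. On $U^n$ put
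$$K_n^\chi=K_n\otimes\mathcal M^{\boxtimes n}.$$

For a representation $E$ of $S_n$, put $\nu(E)=\dim\operatorname{Hom}_{S_n}(W^{\otimes n},E)$. For $n\geq 1$, the representation
$$W^{\otimes n}=\bigoplus_{a+b=n}\operatorname{Ind}_{S_a\times S_b}^{S_n}(1\boxtimes\operatorname{sgn})$$
is the sum of all hook representations, each taken twice. Thus $\nu(E)$ is twice the number of hooks in $E$. It is additive, and it is unchanged by duality and by twisting with $\operatorname{sgn}$. Frobenius reciprocity gives $\nu(\operatorname{Ind}(E_1\boxtimes E_2))=\nu(E_1)\nu(E_2)$.

**Lemma (3.2).** *Let $n\ge3$ be odd, and let $\sigma$ be an $n$-cycle. Let $E$ be a representation of $S_n$, and let $F$ be an endomorphism of $E$ commuting with $A_n$. If the eigenvalues of $F$ have absolute value at most $\rho$, then*
$$|\operatorname{tr}(F\sigma\mid E)|\le\sqrt n\,\rho\,\nu(E).$$

*Proof.* Write $E=\bigoplus_\tau\tau\otimes E_\tau$, where $\tau$ runs over the irreducible representations of $A_n$. Then
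$$\operatorname{tr}(F\sigma\mid E)=\sum_\tau\operatorname{tr}(\sigma\mid\tau)\operatorname{tr}(F\mid E_\tau).$$
An irreducible character of $S_n$ takes the value $\pm1$ at $\sigma$ if its diagram is a hook, and $0$ otherwise. It stays irreducible on $A_n$ unless the diagram is self-conjugate.

For self-conjugate diagrams we use Frobenius' formula [FH, Proposition 5.3]. Each of the two constituents takes half the original value at $\sigma$, unless the diagram is the self-conjugate hook. For that hook the values are $(\eta\pm\sqrt{\eta n})/2$, where $\eta=(-1)^{(n-1)/2}$.

So only constituents $\tau$ of hooks contribute, and they satisfy $|\operatorname{tr}(\sigma\mid\tau)|\le\sqrt n$. Such a $\tau$ occurs only in hooks, and each hook has at most two constituents. Hence the corresponding $E_\tau$ have total dimension at most $\nu(E)$. □

**Proposition (3.3).** *For some $B=B(\zeta)$ with $\zeta^2$ of order $d$, we have the coefficientwise inequality*
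$$\sum_{i,n}\nu\bigl(H^i_c(U^n_k,K^\chi_n)\bigr)s^iu^n\le H_B(u)^r\,T_B(s,u).$$

We first transfer the problem to $\mathbf C$. Let $R$ be the ring of Witt vectors of $k$, and embed $R$ in $\mathbf C$. Lift the zeros of $Q$ to $R$. Then $U$ lifts to $R$. So do all our Kummer sheaves, since their orders are prime to $q$. This defines $K_n$ and $K_n^\chi$ over $\mathbf C$ as well.

**Lemma (3.4).** *As representations of $S_n$, we have $H^i_c(U^n_k,K_n^\chi)\simeq H^i_c(U^n_{\mathbf C},K_n^\chi)$.*

*Proof.* Let $\mathcal N=\Delta_n^*\mathcal L_\psi\otimes\mathcal M^{\boxtimes n}[n]$. Consider the affine open immersions
$$X_n\cap U^n\xrightarrow{\ j\ }U^n\xrightarrow{\ g\ }Y=(\mathbf P^1_R)^n .$$
On each geometric fiber, $g_!K_n^\chi$ is the image of the natural map of perverse sheaves $g_!j_!\mathcal N\to g_!Rj_*\mathcal N$.

The boundary consists of the diagonals and the divisors $x_i=z$, where $z$ is $\infty$ or a lifted zero of $Q$. These sections $z$ are pairwise disjoint. Blow up the intersections of the boundary divisors in order of increasing dimension. We obtain $\widetilde Y\to Y$, with $\widetilde Y$ smooth and proper over $R$ and with boundary a relative normal crossings divisor. The preimage of $Y\setminus U^n$ is a union of boundary components.

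Each of $g_!j_!\mathcal N$ and $g_!Rj_*\mathcal N$ is the direct image of an extension of $\mathcal N$ to $\widetilde Y$, by $!$ along some components and by $*$ along the others. Étale locally, such an extension is an external product of $!$- and $*$-extensions of Kummer sheaves from $\mathbf G_m$ to $\mathbf A^1$. It is therefore locally acyclic over $R$, and its formation commutes with base change.

By proper base change, the nearby cycle functor takes our two complexes on the generic fiber to the corresponding complexes on the special fiber. This functor is exact on perverse sheaves [Il, 4.5], so it takes the image to the image. Since $Y$ is proper, the assertion follows. All the identifications are $S_n$-equivariant. □

*Proof of (3.3).* By (3.4) we may work over $\mathbf C$. We repeatedly use the following factorization. Divide the coordinates into blocks of sizes $n_1,\dots,n_p$. Where coordinates in different blocks are distinct, $\Delta_n$ is the product of the $\Delta_{n_i}$ and a unit. On that open set, $K_n$ is the tensor product of $K_{n_1}\boxtimes\dots\boxtimes K_{n_p}$ with a local system of rank one.

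*The plane.* Let $\pi:\mathbf C^n\to\operatorname{Sym}^n\mathbf C$ be the quotient map. A half twist makes the discriminant wind once around $0$. Hence $(\pi_*K_n\otimes W^{\otimes n})^{S_n}$ is the sheaf $\mathrm{IC}_n$ of (1.4), where $-\zeta$ is the monodromy of $\mathcal L'$. In particular $\zeta^2$ has order $d$. The Verdier dual of $K_n$ is its complex conjugate, so (1.4) gives
$$\nu(H^i_c(\mathbf C^n,K_n))=\nu(\mathcal H^{-i}(K_n)_0)=\dim\operatorname{Tor}_i^B(\mathbf C,\mathbf C)_n. \tag{a}$$

*The real line.* Let $\iota:\mathbf R^n\to\mathbf C^n$ be the inclusion. By [KS1, Proposition 2.2], if a perverse sheaf $\mathcal F$ is constructible with respect to a complexified real hyperplane arrangement, then $\iota^!\mathcal F$ is concentrated in degree $0$. For our central arrangement this sheaf is conic, so its global cohomology is its stalk at $0$. By duality, $H^i_c(\mathbf R^n,K_n)=0$ for $i\neq0$.

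We can therefore compute $H^0_c$ from an Euler characteristic. The $S_n$-orbits of faces in $\mathbf R^n$ correspond to compositions $(n_1,\dots,n_p)$ of $n$. Such a face is an open cell of dimension $p$, fixed pointwise by its stabilizer. The stalk of $K_n$ along it is $\bigotimes_i(K_{n_i})_0$. Thus (a) gives
$$\sum_n\nu(H^0_c(\mathbf R^n,K_n))u^n=\sum_{p\ge0}(-1)^p\bigl(T_B(-1,u)-1\bigr)^p=\frac1{T_B(-1,u)}=H_B(u). \tag{b}$$
The last equality comes from the minimal free resolution of $\mathbf C$ over $B$.

*The punctured plane.* Draw disjoint parallel rays from the $r$ punctures to infinity. Then $U$ is the disjoint union of the open rays $I_1,\dots,I_r$ and a simply connected open set $D$. Filter $U^n$ by the number of coordinates lying on the rays. The strata are disjoint unions of $S_n$-translates of the sets
$$D^{n_0}\times I_1^{n_1}\times\dots\times I_r^{n_r}.$$
Each such set is contractible, so the restriction of $K_n^\chi$ to it is that of $K_{n_0}\boxtimes\dots\boxtimes K_{n_r}$. This identification is equivariant up to a character of $\prod S_{n_i}$, which does not affect $\nu$.

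There is an orientation-preserving homeomorphism from $D$ to $\mathbf C$. There is also one from a neighborhood of $I_i$ to $\mathbf C$ which takes $I_i$ to $\mathbf R$. Their powers preserve the diagonal stratification and the local system, and hence its intermediate extension. So $D$ contributes the series $T_B(s,u)$ by (a), and each ray contributes $H_B(u)$ by (b). The Künneth formula and the long exact sequences of the filtration give the inequality. □

**Corollary (3.5).** *Over $k$, we have $\sum_i\nu(\mathcal H^i(K_m)_0)\ll(\lambda+\varepsilon)^m$.*

*Proof.* The sheaf $K_m$ is equivariant for the contracting action $c\cdot x=c^dx$ of $\mathbf G_m$. By the contraction principle [Sp], restriction to the origin is an isomorphism $H^i(\mathbf A^m_k,K_m)\simeq\mathcal H^i(K_m)_0$. The left side is dual to $H_c^{-i}$ of the corresponding sheaf for $\overline\psi$. Now apply (3.3) with $r=0$ and (1.10) with $s=1$. □

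**(3.6)** We now prove (1.9). Let $n\ge3$ be odd, and put $\Lambda=\max(\lambda,q^{1/\kappa})+\varepsilon$. Let $F$ denote Frobenius. Choose the cyclic shift $\sigma$ so that the fixed points of $F\sigma$ on $U^n$ are
$$x_\alpha=(\alpha,\alpha^q,\dots,\alpha^{q^{n-1}}),\qquad\alpha\in U(\mathbf F_{q^n}).$$
Since $\sigma\in A_n$, we may twist the pair $(U^n,K_n^\chi)$ by $\sigma$. The trace formula for the twist reads
$$\sum_{\alpha\in U(\mathbf F_{q^n})}L(\alpha)=\sum_i(-1)^i\operatorname{tr}\bigl(F\sigma\mid H^i_c(U^n_k,K_n^\chi)\bigr), \tag{c}$$
where $L(\alpha)$ is the alternating trace of $F\sigma$ on the stalk at $x_\alpha$.

By Deligne [De], the eigenvalues of $F$ on $H^i_c$ have absolute value at most $q^{(n+i)/2}$. By (3.2) and (3.3), the right side of (c) is bounded by $\sqrt n\,q^{n/2}$ times the coefficient of $u^n$ in $H_B(u)^r\,T_B(\sqrt q,u)$. By (1.10), this series converges at $u=1/\Lambda$. So the right side of (c) is $O(\sqrt n\,q^{n/2}\Lambda^n)$.

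If $\alpha$ has degree $n$ and minimal polynomial $P$, then $x_\alpha\in X_n$. In this case (2.1)(1) gives $L(\alpha)=-\psi(M(P))\chi(P)$. These points contribute $-n$ times the sum in (1.9).

It remains to bound the terms with $\alpha$ of degree $e<n$. Then $m=n/e$ is odd and at least $3$. Reading indices modulo $n$, put
$$\Delta_{(i)}=\Delta_m(x_i,x_{i+e},\dots,x_{i+(m-1)e}).$$
An $m$-cycle is even, so $\Delta_{(i)}$ depends only on $i$ modulo $e$. The polynomial $J=\Delta_n/\prod_{i \bmod e}\Delta_{(i)}$ is therefore $\sigma$-invariant, and it does not vanish at $x_\alpha$. On the open set $J\neq0$ we have
$$K_n\simeq J^*\mathcal L_\psi\otimes K_m^{\boxtimes e}.$$

The operator $F\sigma$ permutes the $e$ factors of the stalk cyclically. Its $e$-th power acts on one factor as $F^e\sigma_m$, where $\sigma_m$ is an $m$-cycle. The trace of a cyclic product of maps on a tensor product is the trace of their composite. After translating by $\alpha\in\mathbf F_{q^e}$, we obtain
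$$|L(\alpha)|=\Bigl|\sum_i(-1)^i\operatorname{tr}\bigl(F^e\sigma_m\mid\mathcal H^i(K_m)_0\bigr)\Bigr| .$$

Only degrees $i\le-1$ occur, since $K_m$ is an intermediate extension. By purity, the eigenvalues of $F^e$ have absolute value at most $q^{e(m-1)/2}$. Hence (3.2) and (3.5) give $L(\alpha)\ll\sqrt m\,q^{(n-e)/2}\Lambda^m$.

There are at most $q^e$ such $\alpha$, and $q^{1/2}\le\Lambda^2$. Their total contribution is therefore
$$\ll\sqrt n\,q^{n/2}\Lambda^{2e+n/e}\le\sqrt n\,q^{n/2}\Lambda^{n+2}.$$
Here we used that $2e+n/e\le n+2$ for $1\le e\le n/3$, by convexity. Summing over $e$ and enlarging $\varepsilon$ to absorb powers of $n$, we obtain (1.9). □

## §4. Proof of (1.10)

We degenerate $B$ to a twisted tensor product of algebras in one variable. The calculus of leading words used here is that of Radford, Lalonde–Ram, Rosso and Leclerc (see [Re], [Le]). Bounding homology by such a degeneration follows Ginzburg and Kumar [GK].

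**(4.1)** Identify the standard basis of $W^{\otimes n}$ with the words of length $n$ in $x$ and $y$. Order words lexicographically, with $x<y$. Call a word *good* if it is the largest word occurring in some element of $B_n$. Then $\dim B_n$ is the number of good words of length $n$.

The space $B_n$ is the image of $\Omega_n=\sum_{w\in S_n}\zeta^{\operatorname{inv}(w)}w$. Decomposing $S_{a+b}$ into cosets of $S_a\times S_b$ shows that $B_{a+b}\subset B_a\otimes B_b$.

**Lemma (4.2).** *Every factor of a good word is good.*

*Proof.* Let $vv'$ be the largest word of $\beta\in B_{a+b}\subset B_a\otimes B_b$. Taking the coefficient of $v$ in the first tensor factor gives an element of $B_b$ with largest word $v'$. Taking the coefficient of $v'$ in the second gives an element of $B_a$ with largest word $v$. □

**(4.3)** We prove (1.10)(1). For $d>2$ it is the trivial bound $\dim B_n\le2^n$. Let $d=2$, so that $\zeta=\pm\sqrt{-1}$. For both $\xi=\zeta$ and $\xi=-\zeta$,
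$$\sum_{w\in S_4}\xi^{\operatorname{inv}(w)}=(1+\xi)(1+\xi+\xi^2)(1+\xi+\xi^2+\xi^3)=0 .$$
So every linear form on $W^{\otimes4}$ which transforms by the trivial or the sign character of $S_4$ vanishes on $B_4$.

The words with no $y$, and those with exactly one $y$, span permutation representations. The words with no $x$, and those with exactly one $x$, span permutation representations twisted by the sign. Each of these four spaces thus carries a linear form of the above kind which is nonzero on every word. Hence none of the words
$$xxxx,\qquad xxxy,\qquad xyyy,\qquad yyyy$$
lies in $B_4$. Each is the smallest word with its number of $y$'s, and $B$ is graded by that number. So none of them is good.

By (4.2), deleting the first and last letters of a good word leaves a word containing neither $xxx$ nor $yyy$. The runs of such a word have length $1$ or $2$, so these words are counted by the Fibonacci recursion. Therefore $\dim B_n\ll\varphi^n$.

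**(4.4)** Recall that a *Lyndon word* is a nonempty word smaller than all its proper nonempty suffixes. Every word is uniquely a non-increasing product $\prod_l l^{a_l}$ of Lyndon words. For $v=\prod l^{a_l}$ and $v'=\prod l^{b_l}$, put $v\odot v'=\prod l^{a_l+b_l}$.

We use Radford's theorem [Re, Theorem 6.1]: among all interleavings of a list of Lyndon words, the largest word is their non-increasing product, and it arises only by permuting equal factors. It follows that $v\odot v'$ is the largest interleaving of $v$ and $v'$. In particular, on words of fixed lengths, $\odot$ is strictly increasing in each argument.

For letters $a,b$, put $\gamma(a,b)=\zeta$, except that $\gamma(y,y)=-\zeta$. Extend $\gamma$ multiplicatively in each argument to words. By the same theorem, the coefficient of $v\odot v'$ in $v*v'$ is
$$c(v,v')=\prod_{l<l'}\gamma(l,l')^{a_lb_{l'}}\cdot\prod_l\binom{a_l+b_l}{a_l}_{\gamma(l,l)}, \tag{d}$$
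where the last factors are Gaussian binomial coefficients.

Choose a basis $(\beta_v)$ of $B$ indexed by the good words, with $\beta_v=v+(\text{smaller words})$. Then
$$\beta_v*\beta_{v'}=c(v,v')\,(v\odot v')+(\text{smaller words}).$$
In particular, $v\odot v'$ is good when $v,v'$ are good and $c(v,v')\ne0$. So the good words span an algebra $\overline B$ with product $v\cdot v'=c(v,v')\,v\odot v'$.

**Lemma (4.5).** *Let $o_l$ be the order of the root of unity $\gamma(l,l)$, and let $|l|$ be the length of $l$. Coefficientwise,*
$$T_B(s,u)\le\prod_l(1+su^{|l|})\prod_{l:\ o_l>1}\frac{1+su^{o_l|l|}}{1-s^2u^{o_l|l|}},$$
*where $l$ runs over the good Lyndon words.*

*Proof.* Filter the reduced bar complex of $B$ in each internal degree by giving $\beta_{v_1}\otimes\dots\otimes\beta_{v_p}$ the label $v_1\odot\dots\odot v_p$. By (4.4), the differential does not raise the label, and the associated graded complex is the bar complex of $\overline B$. Hence $T_B\le T_{\overline B}$.

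A word $\prod l^{a_l}$ is good if and only if every $l^{a_l}$ is good. One implication is (4.2). The other follows from (d), since $c(v,v')\neq 0$ when $v$ and $v'$ have no Lyndon factor in common.

Let $B_{(l)}\subset\overline B$ be the span of the good powers of $l$. Then $\overline B$ is $\bigotimes_lB_{(l)}$, with multiplication twisted by the first product in (d). That product is a bicharacter $\delta(v,v')$ of the exponent vectors. Rescaling $v_1\otimes\dots\otimes v_p$ by $\prod_{i<j}\delta(v_i,v_j)$ identifies the twisted and untwisted bar complexes. Hence $T_{\overline B}=\prod_lT_{B_{(l)}}$.

Let $l$ be a good Lyndon word. If $o_l=1$, then $B_{(l)}=\mathbf C[z]$ with $z=l$. Suppose that $o_l>1$. By the Lucas formula for Gaussian binomials, all the powers of $l$, with the product (d), span the algebra
$$\mathbf C[z]/(z^{o_l})\otimes\mathbf C[z'],$$
where $z$ is the word $l$ and $z'$ is the word $l^{o_l}$. By (4.2), the subalgebra $B_{(l)}$ is either the first factor or the whole algebra.

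Finally, for a generator $z$ of degree $a$, the series $T$ of $\mathbf C[z]$ is $1+su^a$, and that of $\mathbf C[z]/(z^o)$ is $(1+su^a)/(1-s^2u^{oa})$. The inequality follows. □

**(4.6)** We finish the proof of (1.10)(2). First, $o_l|l|\ge\kappa$ whenever $o_l>1$. This is clear if $|l|\ge2$. If $l$ is a letter, then $\gamma(l,l)=\pm\zeta$, which has order $4$ when $d=2$ and order at least $3$ in every case.

Let $0<u<1/\lambda$ and $s^2u^\kappa<1$. Then every denominator in (4.5) is at least $1-s^2u^\kappa>0$. Moreover $\sum_lu^{|l|}\le H_B(u)<\infty$ by (1.10)(1). So the product in (4.5) converges. □

## Appendix

For $q>3$, the monic polynomials represent fewer than half of the nonzero residues modulo $P$. Here we record the result for a product over exactly half of them.

Let $S\subset\mathbf F_q^\times$ contain exactly one element of each pair $\pm c$, and put $g_S=\prod_{c\in S}c$. For $P\in\mathcal P_n$, let $G_S(P)$ be the residue modulo $P$ of the product of all nonzero polynomials of degree less than $n$ with leading coefficient in $S$.

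**Proposition A.** *For odd $n$ we have $G_S(P)=\pm g_S^N$, where $N=(q^n-1)/(q-1)$. Each sign occurs for*
$$\frac{q^n}{2\,\Phi(Q)\,n}+O(q^{(\theta+\varepsilon)n})$$
*of the $P\in\mathcal P_n$ with $P\equiv A\pmod Q$. If $q\equiv3\pmod4$, the two values are $1$ and $-1$.*

*Proof.* Each monic $f$ contributes $g_Sf^{(q-1)/2}$ to the product. Hence $G_S(P)=g_S^N\,M(P)^{(q-1)/2}$, and the count follows from (2.1)(2) and (1.8). Wilson's theorem in $\mathbf F_q$ gives $g_S^2=(-1)^{(q+1)/2}$, which proves the last assertion. □

**Remark.**

1. We assumed $Q$ squarefree so that $\mathcal M$ is tame, as (3.4) requires. The argument does not cover moduli with repeated factors.
2. The proof lets $A_n$ act on the roots of $P$. We know no substitute for this action over $\mathbf Z$, so the Conjecture in (1.1) is not addressed by this method.

## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

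[Ca] L. Carlitz, *On certain functions connected with polynomials in a Galois field*, Duke Math. J. 1 (1935), 137–168.

[De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980), 137–252.

[Di] P. G. L. Dirichlet, *Question d'analyse indéterminée*, J. reine angew. Math. 3 (1828), 407–408.

[ES] J. Ellenberg, M. Shusterman, *Averages of arithmetic functions over conductors of function fields*, arXiv:2601.01242.

[ETW] J. Ellenberg, T. Tran, C. Westerland, *Fox–Neuwirth–Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields*, arXiv:1701.04541.

[FH] W. Fulton, J. Harris, *Representation theory*, Springer, 1991.

[GK] V. Ginzburg, S. Kumar, *Cohomology of quantum groups at roots of unity*, Duke Math. J. 69 (1993), 179–198.

[HP] D. R. Heath-Brown, S. J. Patterson, *The distribution of Kummer sums at prime arguments*, J. reine angew. Math. 310 (1979), 111–130.

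[Ho] A. T. N. Hoang, *Fox–Neuwirth cells, quantum shuffle algebras, and character sums of the resultant*, preprint, 2023.

[Il] L. Illusie, *Autour du théorème de monodromie locale*, Astérisque 223 (1994), 9–57.

[KS1] M. Kapranov, V. Schechtman, *Perverse sheaves over real hyperplane arrangements*, Ann. of Math. 183 (2016), 619–679.

[KS2] M. Kapranov, V. Schechtman, *Shuffle algebras and perverse sheaves*, Pure Appl. Math. Q. 16 (2020).

[Le] B. Leclerc, *Dual canonical bases, quantum shuffles and q-characters*, Math. Z. 246 (2004), 691–732.

[LS] X. Li, M. Sha, *Gauss factorials of polynomials over finite fields*, Int. J. Number Theory 13 (2017).

[Mo] L. J. Mordell, *The congruence ((p−1)/2)! ≡ ±1 (mod p)*, Amer. Math. Monthly 68 (1961), 145–146.

[Pa] S. J. Patterson, *The distribution of general Gauss sums and similar arithmetic functions at prime arguments*, Proc. London Math. Soc. 54 (1987), 193–215.

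[Re] C. Reutenauer, *Free Lie algebras*, Oxford Univ. Press, 1993.

[Ro] M. Rosen, *Number theory in function fields*, Springer, 2002.

[Sa1] W. Sawin, *Square-root cancellation for sums of factorization functions over short intervals in function fields*, Duke Math. J. 170 (2021).

[Sa2] W. Sawin, *General multiple Dirichlet series from perverse sheaves*, J. Number Theory 262 (2024).

[Sp] T. A. Springer, *A purity result for fixed point varieties in flag manifolds*, J. Fac. Sci. Univ. Tokyo 31 (1984), 271–282.

[Th] D. S. Thakur, *Function field arithmetic*, World Scientific, 2004.
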